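# The sharp threshold for computing the probability of intersection

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A_1,\dots,A_n$ be events in a product of probability spaces, each sharing a coordinate with at most $\Delta$ of the others. Fix $c<4e^2$. We prove that if $\Delta$ is large enough and $\mathbf P(A_i)\le c(\Delta+1)^{-2}$ for all $i$, then the probability that none of the events occurs can be computed within relative error $\epsilon$ from the probabilities of the $k$-wise intersections with $k=O(\Delta\ln(n/\epsilon))$. Nothing is assumed about the spaces or about the number of coordinates an event depends on. The constant $4e^2$ matches the known hardness bound, so it is the asymptotically sharp constant in the counting Lovász Local Lemma. The best constant known before was $1/(4e)$.

## 1. Introduction and main results

**(1.1) The setup.** Let $\boldsymbol\Omega=\Omega_1\times\cdots\times\Omega_m$ be a product of probability spaces and let $A_1,\dots,A_n\subset\boldsymbol\Omega$ be events, $n\ge 2$. We write $[A_i]$ for the indicator of $A_i$ and $J_i\subset\{1,\dots,m\}$ for the set of coordinates on which it depends. The events $A_i$ and $A_j$ *share a coordinate* if $J_i\cap J_j\neq\emptyset$. We ask how large the probabilities $\mathbf P(A_i)$ may be if $\mathbf P\left(\bigcap_i\overline A_i\right)$ is to be recovered, with a small relative error, from logarithmically many of the sums
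$$\sigma_k=\sum_{i_1<\dots<i_k}\mathbf P\left(A_{i_1}\cap\dots\cap A_{i_k}\right).$$

Suppose that each event shares a coordinate with at most $\Delta\geq 5$ others. Barvinok [Bar25] proved that $e^{O(\Delta)}\ln(n/\epsilon)$ sums suffice if $\mathbf P(A_i)<(3\Delta)^{-3\mu_i}$. Here $\mu_i=\min\{|J_i|,\Delta_i+1\}$, and $\Delta_i$ is the number of other events that share a coordinate with $A_i$. He asked whether the exponential dependence on $\mu_i$ is needed. We replace his condition by an asymptotically optimal one, and we make the number of sums linear in $\Delta$.

**(1.2) Theorem.** *For every $0<c<4e^2$ there are constants $\Delta_0(c)$ and $C(c)$ such that the following holds. Let $\Delta\ge\Delta_0(c)$ and $0<\epsilon<1$. Then there are*
$$K\le C(c)\,\Delta\ln(n/\epsilon)$$
*and a polynomial $Q=Q_{c,\Delta,n,\epsilon}$ in $K$ variables, with $\deg Q\le K$, such that*
$$\left|\ln\mathbf P\Big(\bigcap_{i=1}^n\overline A_i\Big)-Q(\sigma_1,\dots,\sigma_K)\right|\le\epsilon$$
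*whenever each $A_i$ shares a coordinate with at most $\Delta$ other events and*
$$\mathbf P(A_i)\le\frac{c}{(\Delta+1)^2}\quad\text{for}\quad i=1,\dots,n.\tag{1.2.1}$$
*For $c\le1/6$ one can take $\Delta_0(c)=1$.*

The hypothesis of [Bar25] implies (1.2.1) with $c=1/6$, so Theorem 1.2 covers the whole range of that paper.

If $\Delta$ is fixed and the probability of a $k$-wise intersection can be computed in $2^{O(k)}$ time, we obtain a deterministic approximation algorithm whose running time is polynomial in $n$ and $1/\epsilon$; see Section 2.4. For $c>4e^2$ and large $\Delta$ there is no such algorithm, even a randomized one, unless NP = RP; see Section 4.1.

**(1.3) Example: counting satisfying assignments.** Consider a CNF formula in which every clause has $r$ distinct variables and shares a variable with at most $\Delta$ other clauses. Let $A_i$ be the event that a uniformly random assignment violates the $i$-th clause, so that $\mathbf P(A_i)=2^{-r}$. For each $\delta>0$ and each sufficiently large fixed $r$, Theorem 1.2 lets us approximate the number of satisfying assignments in polynomial time, provided
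$$\Delta\le(2e-\delta)\,2^{r/2}.$$
For large even $r$, the reduction of [B+19] shows that the problem is hard when $\Delta\ge(2e+\delta)2^{r/2}$. Here $2e\approx5.44$, whereas the condition of [L+26] gives the coefficient $1/(2\sqrt e)\approx0.30$.

**(1.4) Connections.** By the Lovász Local Lemma [EL75], the intersection has positive probability if $ep(\Delta+1)\le1$, where $p=\max_i\mathbf P(A_i)$. Approximating that probability under conditions of the same type goes back to Moitra [Moi19]; see [HWY23] and [WY24] for later progress. Mann and Waite [MW25] used the cluster expansion to obtain a bound that is exponentially small in the chromatic number of the dependency graph.

The closest result is due to Liu, Wang, Yin, Zhang and Zhou [L+26]. For finite spaces with the uniform measure, they gave counting and sampling algorithms under the condition
$$p(\Delta+1)^2\le\frac1{4e}.$$
They also pointed out that known reductions give hardness beyond $p\Delta^2=4e^2$. Their method was extended to asymmetric conditions by Achlioptas [Ach26] and by Jain, Mizgerd and Pham [JMP26]. For counting, Theorem 1.2 closes the remaining gap, a factor of $16e^3\approx321$, as $\Delta\to\infty$.

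We use several earlier ideas.

- The interpolating polynomial is that of [Bar25], as is the idea of carrying through the induction a bound for modified factors.
- Lemma 2.3, which gives the case $c\le1/6$, is a complex variant of the 2-tree expansion of [L+26].
- Lemma 3.7 is modeled on Weitz's recursion for the hard-core model [Wei06], analyzed with square roots as in the work of Michelen and Perkins on repulsive gases [MP21].
- Freezing coordinates until correlations become small is in the spirit of correlation rounding [RT12].

## 2. The method and preliminaries

**(2.1) The method.** Let $D=\Delta+1$. Let $N(i)$ consist of $i$ and of all $j$ with $J_i\cap J_j\ne\emptyset$, so that $|N(i)|\le D$. For a set $T$ of indices, $J_T$ and $N(T)$ denote the corresponding unions. For $F\subset\{1,\dots,n\}$, let
$$G_F(z)=\mathbf E\prod_{i\in F}\left(1-z[A_i]\right),\qquad G=G_{\{1,\dots,n\}}.$$
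Then $G(1)=\mathbf P\left(\bigcap_i\overline A_i\right)$ and $G(z)=1+\sum_{k\ge1}(-z)^k\sigma_k$. Theorem 1.2 follows from two results on the zeros of $G$. The first is the main one and is proved in Section 3.

**(2.2) Theorem.** *For every $0<c<4e^2$ there are $0<\eta\le 1/20$ and $\Delta_0$ such that if $\Delta\ge\Delta_0$ and (1.2.1) holds, then*
$$G(t\zeta)\ne0\quad\text{for all}\quad0\le t\le1\quad\text{and}\quad|\zeta-1|\le\eta.$$

**(2.3) Lemma.** *Let $\Delta\ge1$. If $|1-z|\le1+\frac1{100D}$ and $|z|\,\mathbf P(A_i)\le0.18/D^2$ for all $i$, then $G(z)\ne0$.*

*Proof.* Let $s=1/(2D^2)$ and $\gamma=0.18e^{0.01}/D^2$, so that $\gamma\le s/e$. Write $\langle g\rangle_F=\mathbf E\,g\prod_{i\in F}(1-z[A_i])$. We prove two claims by induction on $|F|$, the case $F=\emptyset$ being clear.

(a) We have $G_F\ne0$, and $|G_{F\setminus i}|\le e^s|G_F|$ for $i\in F$.

(b) Suppose that $|g|\le1$ and that $g$ depends only on the coordinates in $U$. Let $I=\{i\in F:J_i\cap U\ne\emptyset\}$. Then $|\langle g\rangle_F|\le e^{2s|I|}|G_F|$.

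For (a), we have $G_{F\setminus i}-G_F=z\langle[A_i]\rangle_{F\setminus i}$. Condition on the coordinates in $J_i$. The product of the factors at $N(i)\setminus i$ has modulus at most $e^{0.01}$ and shares a coordinate with at most $\Delta(\Delta-1)$ of the remaining events. The induction hypothesis gives
$$|G_{F\setminus i}-G_F|\le\gamma e^{2s\Delta(\Delta-1)}|G_{F\setminus N(i)}|\le\gamma e^{2s\Delta^2}|G_{F\setminus i}|\le se^{-s}|G_{F\setminus i}|.$$
Since $1-se^{-s}\ge e^{-s}$, claim (a) follows.

Claim (b) is clear if $I=\emptyset$. Otherwise, expand the product over $I$ and group the subsets of $I$ by their lexicographically first maximal independent subset $T$:
$$\prod_{i\in I}(1-z[A_i])=\sum_T(-z)^{|T|}\prod_{i\in T}[A_i]\prod_{j\in I_T}(1-z[A_j]).$$
Here $T$ ranges over the subsets of $I$ with pairwise disjoint $J_i$, and $I_T$ consists of those $j\in I$ that lie in $N(i)$ for some $i\in T$ with $i<j$.

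In the term of $\langle g\rangle_F$ that corresponds to $T$, condition on the coordinates in $J_T$ and integrate out those in $U\setminus J_T$. Let $F'=F\setminus(I\cup N(T))$. Apart from $(-z)^{|T|}\prod_{i\in T}[A_i]$, we are left with $\langle h\rangle_{F'}$, where $|h|\le e^{0.01|T|}$ and $h$ depends only on $J_{N(T)}$. By (b) for $F'$ and by (a), the term has modulus at most
$$\gamma^{|T|}e^{2s\Delta(\Delta-1)|T|}e^{s(|I|+\Delta|T|)}|G_F|\le s^{|T|}e^{s|I|}|G_F|.$$
Summing over $T$ proves (b). ∎

For $c\le1/6$, Lemma 2.3 gives the conclusion of Theorem 2.2 with $\eta=1/20$ and $\Delta_0=1$.

**(2.4) From zeros to Theorem 1.2.** We use the interpolation method [Bar16]. Let $\delta=1/(100D)$, let $\beta>0$ be small in terms of $\eta$, and let $w=e^{-1-1/\beta}$. Define $\omega=\omega(s)$ by
$$\frac{1-s}{1+s}=\frac{\delta}{1-w}\cdot\frac{\omega-w}{1+\delta-\omega}.$$
This maps the disc $|s|<1$ onto the disc with diameter $(w,1+\delta)$, and $\omega(0)=1$. Let $\varphi(s)=-\beta\ln\omega(s)$. Then $\varphi(0)=0$ and $\varphi(s_0)=1$ for some $0<s_0\le1-\delta w$.

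Write $z=\varphi(s)=\beta(u+v\sqrt{-1})$. Then $|v|<\pi/2$ and $w\le e^{-u}\le(1+\delta)\cos v$, so that $v^2/2-\delta\le u\le1+1/\beta$. If $|z|\le1/200$, then
$$|1-z|^2\le1-2\beta u+\beta|u|/200+2\beta^2(u+\delta)\le1+\delta,$$
and Lemma 2.3 applies because $c<30$. If $|z|>1/200$, then Theorem 2.2 applies, because $|\operatorname{Im}z|\le2\beta$ and $-\beta\le\operatorname{Re}z\le1+\beta$. In both cases $|1-z|\le1+\delta$, and hence $0<|G(z)|\le e^{n\delta}$.

Thus $\ln G(\varphi(s))=\sum_{k\ge1}c_ks^k$ is holomorphic for $|s|<1$ and has real part at most $n\delta$. Carathéodory's inequality gives $|c_k|\le2n\delta$, and so
$$\Big|\ln G(1)-\sum_{k\le K}c_ks_0^k\Big|\le\frac{2n}{w}e^{-K\delta w}.$$
Each $c_k$ is a polynomial of degree at most $k$ in $\sigma_1,\dots,\sigma_k$. This proves Theorem 1.2.

The algorithm needs the first $K$ Taylor coefficients of $\ln G$ at $0$, which are found as in [PR17]. We have $\ln G=\sum_T\Pi_T$, where $\Pi_T=\sum_{F\subset T}(-1)^{|T\setminus F|}\ln G_F$. The series $\Pi_T$ is divisible by $z^{|T|}$, and it vanishes unless $T$ is connected in the dependency graph. There are at most $n(e\Delta)^k$ connected sets of size $k$. So for fixed $c$ and $\Delta$, only $(n/\epsilon)^{O(1)}$ intersections are needed.

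We now collect the probabilistic tools. A family of functions on $\boldsymbol\Omega$ is *read-$M$* if, for each coordinate, at most $M$ of the functions depend on it. A probability is *negligible* if it tends to $0$ faster than every power of $1/D$ as $D\to\infty$.

**(2.5) Lemma.** *If $X_i\ge0$ form a read-$M$ family, then*
$$\mathbf E\prod_iX_i\le\prod_i\left(\mathbf EX_i^M\right)^{1/M}.\tag{2.5.1}$$
*If moreover $X_i\le1$ and $\sum_i\mathbf EX_i\le\mu$, then for all $\beta\ge0$,*
$$\mathbf P\Big(\sum_iX_i\ge s\Big)\le\exp\frac{(e^\beta-1)\mu-\beta s}{M}.\tag{2.5.2}$$

*Proof.* Inequality (2.5.1) is Finner's [Fin92]. Applying it to $e^{\beta X_i/M}$ and using Markov's inequality gives (2.5.2); compare [G+15]. ∎

**(2.6) Lemma.** *Fix $M$ and $\varepsilon>0$. Let $U_i$, $i\in I$, be sets of coordinates, with each coordinate lying in at most $M$ of them. For $T\subset I$, let $\psi_T:\boldsymbol\Omega\to\mathbb C$ depend only on $\bigcup_{i\in T}U_i$. Suppose that, at every point,*
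$$\sum_T2^{|T|}|\psi_T|\le1\quad\text{and}\quad\sum_{T\ni i}|\psi_T|\le D^{-1/2}\quad\text{for all}\quad i\in I.$$
*Then $R=\sum_T\psi_T$ satisfies $|R-\mathbf ER|\le\varepsilon$ outside a set of negligible probability.*

*Proof.* We may assume that the $\psi_T$ are real. The terms with $|T|>j$ contribute at most $2^{-j}$, so we may also assume that they vanish for some $j=j(\varepsilon)$.

Color the elements of $I$ independently and uniformly with $h=\lceil\ln^2D\rceil$ colors. Let $R_s$ be the sum of $h^{|T|}\psi_T$ over the sets $T$ all of whose elements have color $s$. For a fixed $x\in\boldsymbol\Omega$, the random variable $R_s(x)$ has mean $R(x)$ and variance at most
$$h^j\sum_{T\cap T'\ne\emptyset}|\psi_T(x)\psi_{T'}(x)|\le jh^jD^{-1/2}.$$
So, uniformly in $x$, the inequality $\max_s|R_s(x)-R(x)|\le\varepsilon$ holds for a $1-o(1)$ fraction of the colorings. Call a coloring *good* if this inequality holds on a set of $x$ of measure at least $5/6$. By Markov's inequality, a $1-o(1)$ fraction of the colorings are good.

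Let $\mu$ be a median of $R$. For a good coloring, $\mathbf P(R_s>\mu+\varepsilon)\le2/3$ for each $s$. The family $R_1,\dots,R_h$ is read-$M$, so by (2.5.1) all $R_s$ exceed $\mu+\varepsilon$ with probability at most $(2/3)^{h/M}$. On the other hand, if $R(x)>\mu+2\varepsilon$, then at least half of all colorings are good and have all $R_s(x)>\mu+\varepsilon$. Therefore
$$\mathbf P(R>\mu+2\varepsilon)\le2(2/3)^{h/M},$$
which is negligible. The lower tail is treated in the same way. Since $|R|\le1$, we get $|\mathbf ER-\mu|\le2\varepsilon+o(1)$. Rescaling $\varepsilon$ finishes the proof. ∎

## 3. Proof of Theorem 2.2

Fix $z=t\zeta$ and let $p=c/D^2$. We compare the complex expectation at $z$ with the positive expectation at $t$. Conditioning on an event replaces its neighbors by events that may be far more likely, so we work with a larger class of products.

The proof shows that a product with an irregular feature can be reduced to simpler ones. In a regular product, the effect of one modified factor is expressed through the effects of its neighbors, and this recursion contracts when $c<4e^2$. We run it for a bounded number of steps only, and then apply the induction hypothesis.

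**(3.1) Constants and systems.** Since $\sqrt c<2e$, we can choose $0<\kappa\le1/20$ and $\lambda<1$ such that
$$\frac{\rho\sqrt c}{2}<\lambda,\quad\text{where}\quad\rho=\frac{e^{6\kappa}}{e(1-2\kappa)}<1.\tag{3.1.1}$$
We then choose, in this order:

- a large integer $M_0\ge500/\kappa$;
- an integer $L$ with $9M_0\lambda^{L/2}\le\kappa/4$;
- perfect squares $M_1,\dots,M_{L+2}$, where $M_{j+1}$ is large in terms of $M_j$;
- a small $\eta>0$.

Let $M_*=M_{L+2}$, $\Lambda=\eta^{-M_*}$ and $\overline M=\Lambda M_0$. Finally, $D$ is large in terms of all of these. The constants in $O(\cdot)$ are absolute and those in $O_M(\cdot)$ depend only on $M$. The symbol $o(\cdot)$ refers to $D\to\infty$ with all the constants fixed. No estimate depends on $n$, on $z$ or on the events.

A *factor at $i$* is a function $1-\zeta'a$, where $\zeta'$ is a number with $|\zeta'-1|\le\eta$ and $a:\boldsymbol\Omega\to[0,1]$ depends only on $J_i$. Its *defect* is $\mathbf Ea$. Note that
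$$|1-\zeta'a|\le1-(1-\eta)a.$$
The factor is *soft* if $\zeta'=1$ and $a\le1-\eta$. The function $1-z[A_i]$ is a factor of defect at most $p$.

A *system* $\Phi$ consists of disjoint sets $F,B\subset\{1,\dots,n\}$ and soft factors $1-a_b$ at all $b\in B$, such that $|N(i)\cap B|\le M_*$ for all $i\in F$. We call the indices in $F$ *intact* and those in $B$ *active*. We write $q_b=\mathbf Ea_b$ and $|\Phi|=|F|+|B|$. The system $\Phi-T$ is obtained by deleting the indices in $T$. For a bounded function $g$, let
$$G(\Phi,g)=\mathbf E\,g\prod_{b\in B}(1-a_b)\prod_{i\in F}(1-z[A_i]),$$
and let $Z(\Phi,g)$ be the same expression with $t$ in place of $z$. We omit $g$ when $g=1$, and we write $G_F=G_F(z)$ and $Z_F=G_F(t)$.

If $u$ assigns values to a set $U$ of coordinates, then $f^u$ denotes $f$ with these coordinates *frozen* at $u$. We write $q_b(u)=\mathbf Ea_b^u$. If $U\cap J_F=\emptyset$, then $\Phi^u$ is the system with the functions $a_b^u$. For $S\subset B$, let
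$$\operatorname{gap}(S)=\sum_{b\in B}\left(\mathbf E_ue^{-Dq_b(u)}-e^{-Dq_b}\right),$$
where $u$ is a random assignment to $J_S$. Every term lies in $[0,1]$ by Jensen's inequality.

For $M_0\le M\le\overline M$, or $M$ four times such a number, we call $\Phi$ *$M$-light* if

1. $|N(i)\cap B|\le M$ for all $i\in F$;
2. the family $a_b$, $b\in B$, is read-$M$;
3. $q_b\le M/D$ for all $b\in B$;
4. $\operatorname{gap}(S)\le M\sqrt D$ for all $S\subset B$ with $|S|\le(\ln D)/M$.

This property survives deleting indices and increasing $M$. We set $\Lambda'=1$ if $\Phi$ is $\overline M$-light, and $\Lambda'=\Lambda$ otherwise.

Finally, let
$$\Theta(\Phi)=\exp\Big(D^{-2}\sum_{i\in F}|N(i)\cap B|\Big)\prod_{b\in B}\left(2-D^{-1/4}e^{-Dq_b}\right)^{1/D},$$
$$W(\Phi)=|G_F|\left(\frac{Z(\Phi)}{Z_F}\right)^{1-\kappa}\Theta(\Phi)^\kappa.$$
Adding an active index multiplies $\Theta$ by a number between $e^{1/(2D)}$ and $e^{2/D}$. Changing $O_M(D)$ of the defects multiplies it by $1+o(1)$.

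**(3.2) The induction hypothesis.** We prove the following statements by induction on $\nu$.

• *Statement I.* Let $|\Phi|\le\nu$. Then $G_F\ne0$ and $Z(\Phi)>0$. For $i\in F$, we have
$$|G_{F\setminus i}|\le e^{2p}|G_F|\quad\text{and}\quad Z(\Phi-i)\le e^{2\Lambda'p}Z(\Phi).$$
If $\Phi$ is $M$-light with $M\le\overline M$, then $Z(\Phi-b)\le e^{2M/D}Z(\Phi)$ for $b\in B$.

• *Statement II.* Let $g$ be a product of $k$ factors at distinct indices outside $F\cup B$; we call these factors *loose*. If $|\Phi|+k\le\nu$, then
$$|G(\Phi,g)|\le e^{3\kappa k/D}\,W(\Phi).$$

Both statements are trivial for $\nu=0$, and Statement I for $\nu=n$ contains Theorem 2.2. From now on we assume that both hold for $\nu-1$.

**(3.3) Remarks.** *Deleting.* Whenever Statement I is available for $\Phi$, we have
$$W(\Phi-i)\le e^{4\Lambda'p}W(\Phi)\ \text{ for }i\in F,\qquad W(\Phi-b)\le\eta^{-1}W(\Phi)\ \text{ for }b\in B.\tag{3.3.1}$$
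If $\Phi$ is $M$-light with $M\le\overline M$, then $\eta^{-1}$ can be replaced by $e^{2M/D}$. The same bounds hold for $Z$.

*Inserting.* Let $g$ be a product of $k$ loose factors with $|\Phi|+k<\nu$, and let $h\ge0$ depend only on $J_T$. Then
$$|G(\Phi,gh)|\le(\mathbf Eh)\,e^{3\kappa(k/D+|T|)}\,W(\Phi-N(T)).\tag{3.3.2}$$
Indeed, condition on the coordinates in $J_T$, regard the at most $D|T|$ factors of $\Phi$ at $N(T)$ as loose, and apply Statement II. The real counterpart is immediate: $Z(\Phi,gh)\le(\mathbf Eh)Z(\Phi-N(T))$ whenever $0\le g\le1$.

*Freezing.* Let $u$ be a random assignment to a set $U$ disjoint from $J_F$. Then $\mathbf EZ(\Phi^u)=Z(\Phi)$. The functions $q_b(u)$ form a read-$D$ family, so (2.5.1) gives $\mathbf E\Theta(\Phi^u)\le\Theta(\Phi)$. If $U=J_S$, it gives this bound with the extra factor $\exp(-D^{-5/4}\operatorname{gap}(S)/2)$. By Hölder's inequality,
$$\mathbf EW(\Phi^u)\le W(\Phi),\quad\text{and}\quad\mathbf EW(\Phi^u)\le e^{-\kappa D^{-5/4}\operatorname{gap}(S)/2}\,W(\Phi)\ \text{ if }U=J_S.\tag{3.3.3}$$

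*Large defects are rare.* Let $\Phi$ be $M$-light, let $S\subset B$ with $|S|\le5M$, and let $u$ be a random assignment to $J_S$. Put $\widehat q_b(u)=q_b(u)$ if $q_b(u)>2M/D$, and $\widehat q_b(u)=0$ otherwise. For $0\le s_0\le M$, the function $e^{-s}-e^{-s_0}+e^{-s_0}(s-s_0)$ is non-negative, and it is at least $e^{-M}s/4$ for $s>2M$. Taking $s=Dq_b(u)$ and $s_0=Dq_b$, we get
$$\sum_{b\in B}\mathbf E\,\widehat q_b(u)\le\frac{4e^M\operatorname{gap}(S)}{D}=O_M(D^{-1/2}).\tag{3.3.4}$$

An active factor may share coordinates with $\Delta$ other active factors of total defect about $M$, so the Local Lemma does not apply to light systems. The next lemma takes its place.

**(3.4) Lemma.** *Fix $\varepsilon>0$. Let $\Phi$ be $M$-light, with $M\le\overline M$ and $|\Phi|\le\nu$. Let $S\subset B$ with $1\le|S|\le5M$, and let $\Psi=\Phi-S-(N(S)\cap F)$. For an assignment $u$ to $J_S$, let $\Psi[u]$ be obtained from $\Psi^u$ by deleting all active $b$ with $q_b(u)>2M/D$. Then, outside a set of $u$ of negligible probability, $\Psi[u]$ is $4M$-light and*
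$$|G(\Psi[u])-G(\Psi)|\le\varepsilon W(\Psi),\qquad|Z(\Psi[u])-Z(\Psi)|\le\varepsilon Z(\Psi).$$

*Proof.* Let $I=(N(S)\cap B)\setminus S$ and $\Psi_0=\Psi-I$. Since $|I|\le5MD$, we have $W(\Psi_0)=O_M(W(\Psi))$. For $b\in I$, let $\bar a_b^u=a_b^u$ if $q_b(u)\le2M/D$, and $\bar a_b^u=0$ otherwise. Then
$$G(\Psi[u])=\sum_{T\subset I}\psi_T(u),\quad\text{where}\quad\psi_T(u)=(-1)^{|T|}G\Big(\Psi_0,\prod_{b\in T}\bar a_b^u\Big).$$
By (3.3.1) and (3.3.2), there is $C=O_M(1)$ such that
$$|\psi_T(u)|\le C^{|T|}\,W(\Psi_0)\,\mathbf E\prod_{b\in T}\bar a_b^u.$$

For any $C'=O_M(1)$ and any $u$, inequality (2.5.1) gives $\mathbf E\prod_{b\in I}(1+C'\bar a_b^u)=O_M(1)$. Hence $\sum_T2^{|T|}|\psi_T|=O_M(W(\Psi))$. By the Cauchy–Schwarz inequality, we also have
$$\sum_{T\ni b}|\psi_T(u)|\le C\,W(\Psi_0)\,\mathbf E\,\bar a_b^u\prod_{i\in I}(1+C\bar a_i^u)=O_M\left(D^{-1/2}W(\Psi)\right).$$
The function $\psi_T$ depends only on the coordinates on which the $a_b$ with $b\in T$ depend. So Lemma 2.6 shows that $G(\Psi[u])$ is within $\varepsilon W(\Psi)/2$ of its mean, outside a set of negligible probability.

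To find the mean, regard the factors at $I$ as loose and delete those of large defect one at a time. By (3.3.2),
$$|G(\Psi^u)-G(\Psi[u])|=O_M(W(\Psi))\sum_{b\in I}\widehat q_b(u).$$
Since $\mathbf EG(\Psi^u)=G(\Psi)$, it follows from (3.3.4) that the mean is $G(\Psi)+o(W(\Psi))$. The estimate for $Z$ has the same proof, with $Z$ in place of both $G$ and $W$.

For lightness, only condition 4 needs proof. Let $S'\subset B$ with $|S'|\le(\ln D)/(4M)$, and consider the sum defining $\operatorname{gap}(S')$ in $\Psi^u$. The terms with $b\notin I$ are the same as in $\Phi$, so they total at most $M\sqrt D$. The terms with $b\in I$ form a read-$M$ family of $[0,1]$-valued functions of $u$. Their expectations total at most the gap of $S\cup S'$ in $\Phi$, which is at most $M\sqrt D$. By (2.5.2), their sum exceeds $3M\sqrt D$ with probability at most $e^{-\sqrt D}$. This sum depends on $S'$ only through $S'\cap N(I)$, for which there are $e^{O_M(\ln^2D)}$ possibilities. A union bound completes the proof. ∎

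**(3.5) Induction step, Statement I.** Let $|\Phi|=\nu$. If $F=\emptyset$, then $G_F=1$, and $Z(\Phi)>0$ because the factors are soft. For $i\in F$, Remarks 3.3 give
$$|G_F-G_{F\setminus i}|\le|z|\,p\,e^{3\kappa}|G_{F\setminus N(i)}|\le1.5\,p\,|G_{F\setminus i}|,$$
$$Z(\Phi-i)-Z(\Phi)\le pZ(\Phi-N(i))\le(1+o(1))\Lambda'p\,Z(\Phi-i).$$
In the last inequality we used that $N(i)$ contains at most $M_*$ active indices. This proves all of Statement I except its last claim.

Now let $\Phi$ be $M$-light and let $b\in B$. Apply Lemma 3.4 with $S=\{b\}$ and $\varepsilon=1/2$. For every $u$ we have $Z(\Psi[u])\le Z(\Phi-N(b))=O_M(Z(\Psi))$. Therefore
$$Z(\Phi-b)-Z(\Phi)\le\mathbf E\,a_b(u)Z(\Psi[u])\le\frac{1.5M+o(1)}{D}Z(\Psi).$$
Since $Z(\Psi)\le(1+o(1))Z(\Phi-b)$, the last claim follows.

Next we show that, up to a small error, inserting $a_b$ amounts to making the intact neighbors of $b$ active.

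**(3.6) Lemma.** *Let $0\le j\le L+1$, $M=M_j$ and $\theta=M^{-6}$. Let $\Phi$ be $M$-light with $|\Phi|\le\nu$, and let $b\in B$. Write $a=a_b$, $\Phi_0=\Phi-b$ and $\Gamma=N(b)\cap F$. Let $\tau$ be the restriction to $J_b$ of a random point $x\in\boldsymbol\Omega$.*

*Then one can assign to $x$ a weight $0\le\phi\le a(\tau)$ and, when $\phi>0$, two $M_{j+1}$-light systems $\Phi'$ and $\Phi''$ of size less than $\nu$, with the following properties.*

*(a) The system $\Phi''$ is obtained from $\Phi'$ by adding all $i\in\Gamma$ as active indices. Their defects $q_i$, taken to be $0$ when $\phi=0$, satisfy $\mathbf E(q_i\mid\tau)\le\mathbf P(A_i\mid\tau)$.*

*(b) We have $W(\Phi')\le(1+\theta)W(\Phi_0)$, and*
$$|G(\Phi')-G(\Phi_0)|\le\theta W(\Phi_0),\qquad|Z(\Phi')-Z(\Phi_0)|\le\theta Z(\Phi_0).$$

*(c) We have*
$$|G(\Phi_0,a)-\mathbf E\,\phi\,G(\Phi'')|\le\frac\theta DW(\Phi_0),\qquad|Z(\Phi_0,a)-\mathbf E\,\phi\,Z(\Phi'')|\le\frac\theta DZ(\Phi_0).$$

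*Proof.* Let $M_{j+1}=\ell^2$ and $W_0=W(\Phi_0)$. We reveal the coordinates of $x$ gradually. At each moment we hold an expression $a(\tau)G(\Xi,g)$. Here $\Xi$ is a $4M$-light system that does not depend on the revealed coordinates, and $g$ is a product of $O_M(D)$ loose factors in which the revealed coordinates are frozen. The total number of factors is less than $\nu$.

Only $O_M(D)$ active and $O(D^2)$ intact indices will ever leave $\Xi$. So by (3.3.1), and by Lemma 3.4 in Step 2, we have $W(\Xi)=O_M(W_0)$ throughout. We use four operations.

- *Loosening* moves a factor from $\Xi$ to $g$. It does not change $G(\Xi,g)$.
- *Revealing* coordinates on which $\Xi$ does not depend preserves the conditional expectation of $G(\Xi,g)$.
- *Dropping* a factor of $\Xi$ or $g$ of current defect $q$ changes $G(\Xi,g)$ by $O_M(qW_0)$, in view of (3.3.2).
- *Quitting* sets $\phi=0$. By Statement II, the value that is lost satisfies $|G(\Xi,g)|=O_M(W_0)$.

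*Step 1.* Start from $\Phi_0$, loosen the factors at $N(b)$ and reveal $\tau$. The expression now has expectation $G(\Phi_0,a)$. Let
$$X=\sum_{i\in B\setminus b}\min\{1,\ell\,\widehat q_i(\tau)\}.$$
By (3.3.4), $\mathbf EX=O_M(\ell D^{-1/2})$. Inequality (2.5.2) with $\beta=\frac12\ln D$ bounds $\mathbf P(X\ge4M)$ by a constant times $D^{-2}$. We quit if $X\ge4M$.

Call a set $S$ *admissible* if $b\in S\subset N(b)\cap B$ and $|S|\le5M$. There are at most $D^{5M}$ admissible sets. For such an $S$, let $u$ be the restriction of $x$ to $J_S$. For $i\in B$, put $Y_i=\mathbf E(\widehat q_i(u)\mid\tau)$ if $q_i(\tau)\le2M/D$, and $Y_i=0$ otherwise. The $Y_i$ form a read-$M$ family with values in $[0,2M/D]$, and $\sum_i\mathbf EY_i=O_M(D^{-1/2})$ by (3.3.4). By (2.5.2), the probability that $\sum_iY_i>1/\ell$ for some admissible $S$ is negligible. We quit in this case too.

Now let $S$ consist of $b$ and all $i\in B$ with $\widehat q_i(\tau)\ge1/\ell$. This set is admissible, and
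$$\sum_{i\in B\setminus S}\mathbf E(\widehat q_i(u)\mid\tau)\le\sum_{i\in B\setminus S}\left(\widehat q_i(\tau)+Y_i\right)\le\frac{5M}{\ell}.\tag{3.6.1}$$

*Step 2.* Drop the intact factors of $\Xi$ at $N(S)$; their total defect is $o(1)$. Loosen the active factors at $N(S)$ and reveal $u$. Drop the factors at those $i\in B\setminus S$ for which $q_i(u)>2M/D$; their expected total defect is bounded by (3.6.1).

We quit if $u$ lies in the exceptional set of Lemma 3.4 for $S$ and $\varepsilon=1/\ell$. By a union bound over admissible sets, this has negligible probability. Otherwise, return the remaining factors at $B\setminus S$ to $\Xi$. Then $\Xi$ is the system $\Psi[u]$ of Lemma 3.4. The product $g$ now consists of the factors at $\Gamma$ and the constants $1-a_i(u)$ for $i\in S\setminus b$.

*Step 3.* Drop from $\Xi$ all $i$ with $|N(i)\cap\Gamma|\ge\ell$. For each $i\in\Gamma$, the set $N(i)$ contains at most $D$ intact and at most $M$ active indices. So we drop at most $D^2/\ell$ intact and $MD/\ell$ active factors, of total defect $O_M(1/\ell)$. Reveal all coordinates that lie in at least $\ell$ of the sets $J_i$, $i\in\Gamma$. The system $\Xi$ no longer depends on them.

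*Step 4.* For $i\in\Gamma$, let $a_i$ be the function $(1-\eta)t[A_i]$ with the currently revealed coordinates frozen, and let $q_i=\mathbf Ea_i$. To *expose* $i$ means to drop from $\Xi$ the factors at $N(i)$ and then to reveal $J_i$. We make the following moves, in a fixed order of preference, for as long as one is available.

- If $q_i>\ell^2/D$ and $J_i$ is not fully revealed, expose $i$.
- If a set $S'\subset\Gamma$ with $|S'|\le\ln D$ has gap greater than $\sqrt D$ for the family $(a_i)_{i\in\Gamma}$, expose all its elements.

We quit after $\lceil D/\ell\rceil$ moves of the first kind or $\lceil D^{3/4}\rceil$ moves of the second kind. Thus at most $2D/\ell$ indices are exposed, and the factors dropped have total defect $O_M(1/\ell)$.

Each move of the first kind turns a loose factor into a constant whose modulus has conditional expectation at most $1-\ell^2/D$. Let $\pi$ be the product of these moduli. Then $\pi\,(1-\ell^2/D)^{-r}$, where $r$ counts the moves of the first kind, is a supermartingale. Taking the constants out of $g$, we have $|G(\Xi,g)|=O_M(\pi W_0)$. So the conditional expectation of the value lost by quitting for the first reason is $O_M(e^{-\ell}W_0)$.

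The sum $\sum_{i\in\Gamma}e^{-Dq_i}$ is a submartingale with values in $[0,D]$. Each move of the second kind raises its conditional expectation by more than $\sqrt D$. So the expected number of such moves is at most $\sqrt D$, and we quit for the second reason with conditional probability at most $D^{-1/4}$.

*Step 5.* Let $\Phi'=\Xi$. The fully revealed factors at $\Gamma$ have product $(1-z)^k$ for some $k$. We replace it by $(1-t)^k$, noting that for $k\ge1$,
$$|(1-z)^k-(1-t)^k|\le k\eta t\,(1-(1-\eta)t)^{k-1}\le2\eta.$$
Let
$$\phi=a(\tau)(1-t)^k\prod_{i\in S\setminus b}(1-a_i(u)),$$
and reset $a_i=0$ for the fully revealed $i\in\Gamma$. For each other $i\in\Gamma$, replace the loose factor by $1-a_i$. The two differ by $a_i$ times a number of modulus at most $4\eta$. So by (3.3.2), the total change is $O_M(\eta\ell^2W_0)$. Let $\Phi''$ be $\Phi'$ together with the soft factors $1-a_i$, $i\in\Gamma$. Our expression has become $\phi\,G(\Phi'')$.

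We check that $\Phi''$ is $\ell^2$-light. Conditions 1 and 2 hold with $M+\ell$ by Step 3, and condition 3 holds by Step 4. For condition 4, the active indices fall into two classes, those of $\Phi'$ and those in $\Gamma$. For each active $i$, the set $N(i)$ contains at most $\ell$ indices of the other class. So a set $S'$ with $|S'|\le(\ln D)/\ell^2$ has gap at most $4M\sqrt D+\sqrt D+\ell|S'|\le\ell^2\sqrt D$.

Part (a) holds by optional stopping, since $q_i$ is at most the conditional probability of $A_i$ given all that has been revealed.

For (b), we pass from $\Phi_0$ to $\Psi$, then to $\Psi[u]$, and then to $\Phi'$. The first and last passages delete $O_M(D/\ell)$ active and $O(D^2/\ell)$ intact indices, and are controlled by (3.3.1) and (3.3.2). The middle one is controlled by Lemma 3.4 and by $\Theta(\Psi[u])\le(1+o(1))\Theta(\Psi)$. This gives (b) with $O_M(1/\ell)$ in place of $\theta$, which suffices for large $\ell$.

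For (c), we quit in Steps 1 and 2 with probability $o(1/D)$. All other errors were bounded conditionally on $\tau$, and they are multiplied by $a(\tau)$, whose mean is at most $M/D$. The total error is therefore
$$\left(O_M(1/\ell+\eta\ell^2)+o(1)\right)W_0/D.$$
This is at most $\theta W_0/D$, by the order in which $\ell$, $\eta$ and $D$ are chosen. The procedure is the same for $Z$, and so are the estimates, with $Z$ in place of $W$. ∎

The constant $4e^2$ appears in the next lemma. Let
$$H(\Phi)=\frac{G(\Phi)}{Z(\Phi)},\qquad V(\Phi)=\frac{W(\Phi)}{Z(\Phi)}=\frac{|G_F|}{Z_F^{1-\kappa}}\left(\frac{\Theta(\Phi)}{Z(\Phi)}\right)^\kappa.$$
By Statement II, $|H(\Phi)|\le V(\Phi)$ when $|\Phi|<\nu$.

**(3.7) Lemma.** *Let $\Phi$ be $M_j$-light with $|\Phi|\le\nu$, and let $b\in B$. Write $q=q_b$, $d=|N(b)\cap F|$ and $\chi=1-Z(\Phi)/Z(\Phi-b)$. Then*
$$|H(\Phi)-H(\Phi-b)|\le V(\Phi-b)\left(\sqrt{\chi\alpha}+\frac1{M_jD}\right)\tag{3.7.1}$$
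*holds with $\alpha=6q$ if $j\le L+1$, and with $\alpha=6\lambda^{L-j}\sqrt{qdp}$ if $j\le L$.*

*Proof.* We use the notation of Lemma 3.6. Let $V_0=V(\Phi_0)$, and define $y\ge0$ by $e^{-y}=Z(\Phi'')/Z(\Phi')$. We have the identity
$$H(\Phi)-H(\Phi_0)=-\frac{G(\Phi_0,a)-H(\Phi_0)Z(\Phi_0,a)}{Z(\Phi)}.$$
Statement I gives $Z(\Phi_0)\le(1+\theta)Z(\Phi)$, and part (b) gives $|H(\Phi')-H(\Phi_0)|=O(\theta V_0)$. Since $\mathbf E\phi\le M/D$, parts (b) and (c) yield
$$|H(\Phi)-H(\Phi_0)|\le(1+\theta)^2\,\mathbf E\,\phi e^{-y}|H(\Phi'')-H(\Phi')|+O\left(M^{-5}V_0/D\right),\tag{3.7.2}$$
$$\mathbf E\,\phi e^{-y}\le\chi+O\left(M^{-5}/D\right).\tag{3.7.3}$$
Every system $\Xi$ between $\Phi'$ and $\Phi''$ satisfies $V(\Xi)\le e^{2\kappa+\kappa y}V(\Phi')$. As $M_0$ is large, this gives
$$(1+\theta)^2V(\Xi)\le e^{3\kappa+\kappa y}V_0.\tag{3.7.4}$$

Suppose that some random variable $X\ge0$ satisfies
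$$(1+\theta)^2|H(\Phi'')-H(\Phi')|\le e^{3\kappa+\kappa y}V_0\left(\sqrt X+1/M_{j+1}\right).\tag{3.7.5}$$
By the Cauchy–Schwarz inequality,
$$\mathbf E\,\phi e^{-(1-\kappa)y}\sqrt X\le\left(\mathbf E\,\phi e^{-y}\right)^{1/2}\left(\mathbf E\,\phi e^{-(1-2\kappa)y}X\right)^{1/2}.$$
Hence (3.7.2) and (3.7.3) imply (3.7.1) for every $\alpha=O(M/D)$ with
$$\alpha\ge e^{6\kappa}\,\mathbf E\,\phi e^{-(1-2\kappa)y}X.\tag{3.7.6}$$
Indeed, the error terms total $O(M^{-2}V_0/D)$, which is at most $V_0/(MD)$ because $M_0$ is large.

Since $|H|\le V$ for both $\Phi'$ and $\Phi''$, inequality (3.7.5) holds with $X=4$. As $4e^{6\kappa}\le6$, we may take $\alpha=6q$.

Now let $j\le L$. Pass from $\Phi'$ to $\Phi''$ by adding the indices $i\in\Gamma$ one at a time. Suppose that (3.7.1), at level $j+1$, holds for the addition of $i$ with parameters $\chi_i$ and $\alpha_i$. Since $\prod_i(1-\chi_i)=e^{-y}$, we have $\sum_i\chi_i\le y$. By (3.7.4) and the Cauchy–Schwarz inequality, (3.7.5) holds with $X=y\sum_i\alpha_i$. Also $ye^{-(1-2\kappa)y}\le1/(e(1-2\kappa))$. So (3.7.6) is satisfied as soon as
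$$\alpha\ge\rho\,\mathbf E\,\phi\sum_{i\in\Gamma}\alpha_i.\tag{3.7.7}$$
Taking $\alpha_i=6q_i$ and using part (a), we see that $\alpha=6dp$ is allowed. Since $\min\{q,dp\}\le\sqrt{qdp}$, the case $j=L$ follows.

For $j<L$ we use downward induction. Let $d_i=|N(i)\setminus\Gamma|$. This bounds the number of intact indices of $\Phi'$ in $N(i)$, so we may take $\alpha_i=6\lambda^{L-j-1}\sqrt{q_id_ip}$. Put
$$h_i=\sqrt{\mathbf P(A_i\mid\tau)}\quad\text{and}\quad Y=\sum_{i\in\Gamma}\sqrt{d_i}\,h_i.$$
By part (a) and Jensen's inequality, $\mathbf E\,\phi\sum_i\sqrt{q_id_i}\le\mathbf E\,aY$.

We have $\mathbf Eh_i^2\le p$, and $h_i$ is independent of $h_{i'}$ unless $i'\in N(i)$. Moreover, $d_i+|N(i)\cap\Gamma|\le D$. Therefore
$$\operatorname{Var}Y\le p\sum_{i\in\Gamma}\sum_{i'\in N(i)\cap\Gamma}\frac{d_i+d_{i'}}2=p\sum_{i\in\Gamma}d_i\,|N(i)\cap\Gamma|\le\frac{pdD^2}4.$$
Since $\mathbf EY\le d\sqrt{Dp}$ and $\mathbf Ea^2\le q\le M/D$, we obtain
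$$\mathbf E\,aY\le q\,\mathbf EY+\sqrt{q\operatorname{Var}Y}\le\left(\sqrt q+\tfrac12\right)D\sqrt p\,\sqrt{qd}=\left(\frac{\sqrt c}2+o(1)\right)\sqrt{qd}.$$
By (3.1.1), the value $\alpha=6\lambda^{L-j}\sqrt{qdp}$ satisfies (3.7.7). ∎

**(3.8) Induction step, Statement II.** Let $|\Phi|+k=\nu$. We use a second induction, on $k$, and we write $w=e^{3\kappa k/D}$.

By (3.3.3), it suffices to prove the bound after freezing all coordinates outside $J_F$. So we assume that the active factors depend only on $J_F$. Condition 2 of lightness then follows from condition 1.

For $i\in F$, inequalities (3.3.1) and (3.3.2) give
$$|G(\Phi,g)-G(\Phi-i,g)|\le2\Lambda'p\,wW(\Phi),\tag{3.8.1}$$
and the same holds for subsystems of $\Phi$. Let $R\subset F$ be such that $s=\Lambda'p|R|=o(1)$. Deleting its elements one at a time, we get
$$|G(\Phi,g)|\le|G(\Phi-R,g)|+2se^{4s}wW(\Phi)\quad\text{and}\quad W(\Phi-R)\le e^{4s}W(\Phi).$$
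Since $e^{4s}(2s+e^{-7s})\le1$ for small $s$, Statement II follows once we show that
$$|G(\Phi-R,g)|\le e^{-7s}\,wW(\Phi-R).\tag{3.8.2}$$
There are five cases. In each of them we assume that the earlier ones do not apply.

*Case 1: some $S\subset B$ with $|S|\le\ln D$ has $\operatorname{gap}(S)>\sqrt D$.* Let $R=N(S)\cap F$. This set is non-empty, because the gap is positive and the active factors depend only on $J_F$. Freeze $J_S$ in $\Phi-R$ and in $g$, and apply the induction hypothesis. By (3.3.3),
$$|G(\Phi-R,g)|\le e^{-\kappa D^{-3/4}/2}\,wW(\Phi-R).$$
Since $s\le30\Lambda(\ln D)/D$, we get (3.8.2).

*Case 2: some active or loose factor has defect greater than $M_0/D$.* If $\Phi$ is not $\overline M$-light, then only condition 3 can fail. So whether or not $\Phi$ is $\overline M$-light, there is an active or loose factor $f=1-\zeta'a$, at an index $i$, with defect $q>\Lambda'M_0/D$. Let $R=N(i)\cap F$, so that $s\le30q/M_0$. Let $\Psi=\Phi-R$ and $\Psi_0=\Psi-i$, and let $u$ be a random assignment to $J_i$. By the induction hypothesis,
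$$|G(\Psi,g)|\le w\,\mathbf E\,|f(u)|\,W(\Psi_0^u).$$
We have $\mathbf E|f|Z(\Psi_0^u)\le Z(\Psi)$. We also have $|f|\le1-(1-\eta)a$, $\mathbf E\Theta(\Psi_0^u)\le\Theta(\Psi_0)$ and $\Theta(\Psi_0^u)\ge(1-o(1))\Theta(\Psi_0)$. Hence $\mathbf E|f|\Theta(\Psi_0^u)\le(1-q/2)\Theta(\Psi)$. Hölder's inequality now gives
$$|G(\Psi,g)|\le e^{-\kappa q/2}\,wW(\Psi).$$
Since $\kappa M_0\ge500$, we get (3.8.2).

*Case 3: some $i\in F$ has $|N(i)\cap B|\ge M_0$.* Now $\Phi$ is $\overline M$-light, so $\Lambda'=1$. Deleting $i$ multiplies $\Theta$ by at most $e^{-M_0/D^2}$. Hence
$$W(\Phi-i)\le e^{4p-\kappa M_0/D^2}W(\Phi)\le e^{-12p}W(\Phi).$$
By (3.8.1) and the induction hypothesis, $|G(\Phi,g)|\le(2p+e^{-12p})\,wW(\Phi)\le wW(\Phi)$.

In the remaining two cases, $\Phi$ is $M_0$-light.

*Case 4: $k\ge1$.* Write $g=(1-\zeta'a)g_0$, where $1-\zeta'a$ is one of the loose factors, so that $\mathbf Ea\le M_0/D$. Adding the soft factor $1-(1-\eta)a$ to $\Phi$ gives a system $\Phi^+$ with $W(\Phi^+)\le e^{2\kappa/D}W(\Phi)$. By the induction on $k$, (3.3.1) and (3.3.2),
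$$|G(\Phi,g)|\le|G(\Phi^+,g_0)|+2\eta|G(\Phi,g_0a)|\le\left(e^{-\kappa/D}+O_{M_0}(\eta/D)\right)wW(\Phi).$$
This is at most $wW(\Phi)$, because $\eta$ is small in terms of $M_0$ and $\kappa$.

*Case 5: $k=0$.* If $B=\emptyset$, then $|G(\Phi)|=W(\Phi)$. Otherwise, choose $b\in B$ and apply Lemma 3.7 with $j=0$. We have $\chi\le2M_0/D$ by Statement I, and $qdp\le30M_0/D^2$. By the choice of $M_0$ and $L$,
$$|H(\Phi)-H(\Phi-b)|\le\frac{9M_0\lambda^{L/2}+1/M_0}{D}\,V(\Phi-b)\le\frac{\kappa}{2D}V(\Phi-b).$$
Since $Z(\Phi)\le Z(\Phi-b)$ and $\Theta(\Phi)\ge e^{1/(2D)}\Theta(\Phi-b)$, we conclude that
$$|H(\Phi)|\le\left(1+\frac\kappa{2D}\right)V(\Phi-b)\le V(\Phi).$$
This is Statement II, and the proof of Theorem 2.2 is complete. ∎

## 4. Concluding remarks

**(4.1) Optimality.** We recall the known obstruction; compare [B+19] and [L+26]. Let $c>4e^2$, let $\Delta$ be large, and let $d=\lfloor\Delta/2\rfloor+1$. Take a graph of maximum degree $d$ and occupy its vertices independently with probability $\mu/(1+\mu)$. For each edge, consider the event that both ends are occupied. Each event shares a coordinate with at most $\Delta$ others. Up to an explicit factor, the probability that no event occurs is the partition function of the hard-core model with activity $\mu$.

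Sly and Sun [SS14] proved that, unless NP = RP, this partition function has no fully polynomial randomized approximation scheme on $d$-regular graphs when $d\ge3$ and
$$\mu>\mu_d=\frac{(d-1)^{d-1}}{(d-2)^d}.$$
Since $\mu_d(\Delta+1)\to2e$, we can choose $\mu>\mu_d$ with $\mu^2\le c/(\Delta+1)^2$. Then (1.2.1) holds.

The constant in Theorem 2.2 is optimal without any complexity assumption, by a normal families argument of the kind used in [PeR19]. With $c$, $\Delta$ and $\mu$ as above, suppose that some connected open set $U\supset(0,1]$ contains no zero of $G$ for any family satisfying (1.2.1).

Consider the tree of depth $h$ in which every inner vertex has $d-1$ children. Let $R_h(z)$ be the conditional expectation of $\prod_i(1-z[A_i])$ given that the root is occupied, divided by the one given that it is empty. The activity of the root may be replaced by any number in $[0,\mu]$. Hence $R_h$ is holomorphic on $U$ and omits the ray $(-\infty,-1/\mu]$, so the $R_h$ form a normal family. We have
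$$R_0=1,\qquad R_{h+1}=\left(1-\frac{z\mu R_h}{1+\mu R_h}\right)^{d-1}.$$
For small $z>0$ this recursion is a contraction of $[0,1]$. By Vitali's theorem, $R_h(1)$ converges. But the map $R\mapsto(1+\mu R)^{1-d}$ is injective on $[0,1]$, and its only fixed point there differs from $1$ and is repelling, since $\mu>\mu_d$. This is a contradiction.

**(4.2) What remains open.** Our threshold is asymptotic in $\Delta$, and for $c>1/6$ the value of $\Delta_0(c)$ given by the proof is enormous. We do not determine the exact threshold for a given $\Delta$. The exponent in our running time depends on $\Delta$, whereas the randomized counting algorithms of [L+26] and [JMP26] have an absolute exponent in their smaller range. It would be interesting to extend those algorithms, and the accompanying samplers, to all $c<4e^2$.

## References

[Ach26] D. Achlioptas, *A sampling Lovász Local Lemma*, arXiv:2609.18712 (2026).

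[Bar16] A. Barvinok, *Combinatorics and Complexity of Partition Functions*, Algorithms and Combinatorics **30**, Springer, 2016.

[Bar25] A. Barvinok, *Computing the probability of intersection*, arXiv:2507.10329 (2025).

[B+19] I. Bezáková, A. Galanis, L. A. Goldberg, H. Guo and D. Štefankovič, *Approximation via correlation decay when strong spatial mixing fails*, SIAM Journal on Computing **48** (2019), 279–349.

[EL75] P. Erdős and L. Lovász, *Problems and results on 3-chromatic hypergraphs and some related questions*, Infinite and Finite Sets, North-Holland, 1975, 609–627.

[Fin92] H. Finner, *A generalization of Hölder's inequality and some probability inequalities*, Annals of Probability **20** (1992), 1893–1901.

[G+15] D. Gavinsky, S. Lovett, M. Saks and S. Srinivasan, *A tail bound for read-$k$ families of functions*, Random Structures & Algorithms **47** (2015), 99–108.

[HWY23] K. He, C. Wang and Y. Yin, *Deterministic counting Lovász local lemma beyond linear programming*, SODA 2023, 3388–3425.

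[JMP26] V. Jain, C. Mizgerd and H. T. Pham, *A general counting and sampling Lovász local lemma*, arXiv:2609.23671 (2026).

[L+26] H. Liu, C. Wang, Y. Yin, Y. Zhang and C. Zhou, *A counting and sampling Lovász Local Lemma*, arXiv:2608.08616 (2026).

[MW25] R. L. Mann and G. Waite, *Approximate counting in local lemma regimes*, arXiv:2512.10134 (2025).

[MP21] M. Michelen and W. Perkins, *Potential-weighted connective constants and uniqueness of Gibbs measures*, arXiv:2109.01094 (2021).

[Moi19] A. Moitra, *Approximate counting, the Lovász local lemma, and inference in graphical models*, Journal of the ACM **66** (2019), Art. 10.

[PR17] V. Patel and G. Regts, *Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials*, SIAM Journal on Computing **46** (2017), 1893–1919.

[PeR19] H. Peters and G. Regts, *On a conjecture of Sokal concerning roots of the independence polynomial*, Michigan Mathematical Journal **68** (2019), 33–55.

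[RT12] P. Raghavendra and N. Tan, *Approximating CSPs with global cardinality constraints using SDP hierarchies*, SODA 2012, 373–387.

[SS14] A. Sly and N. Sun, *Counting in two-spin models on $d$-regular graphs*, Annals of Probability **42** (2014), 2383–2416.

[WY24] C. Wang and Y. Yin, *A sampling Lovász local lemma for large domain sizes*, FOCS 2024.

[Wei06] D. Weitz, *Counting independent sets up to the tree threshold*, STOC 2006, 140–149.
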